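# The Bourgain–Spencer conjecture, with sharp asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=\nabla^*a\nabla$ be a uniformly elliptic operator on $\mathbb Z^d$ or $\mathbb R^d$, $d\ge2$, with stationary, rapidly mixing coefficients. Ensemble averages of solutions are governed by a convolution operator $\nabla^*B\nabla$. We prove that the kernel of $B$ is $O(|x|^{-3d})$ at every ellipticity contrast. This proves the Bourgain–Spencer conjecture, with the endpoint exponent. The kernel has a complete asymptotic expansion, and we compute its leading term. That term is nonzero for every non-constant uniformly elliptic i.i.d. conductance model, so the exponent is optimal. We deduce an expansion to all orders of the annealed Green's function and of all its derivatives.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and $X=\mathbb Z^d$ or $\mathbb R^d$. On the lattice, integrals are sums, $\nabla$ is the forward difference, and frequencies lie in the torus $[-\pi,\pi]^d$. We write $q(\xi)$ for the symbol of $\nabla$ and $\Pi$ for the orthogonal projection onto gradients. Thus $\hat\Pi=qq^*/|q|^2$.

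Let $a$ be a stationary measurable random field of real $d\times d$ matrices on $X$, not necessarily symmetric, and let $L=\nabla^*a\nabla$. We assume:

**(E)** There are $0<\lambda\le\Lambda$ such that $v\cdot av\ge\lambda|v|^2$ and $|av|\le\Lambda|v|$ for all $v\in\mathbb R^d$.

**(M)** There is $\kappa$ such that, for every $M$,
$$|\operatorname{Cov}(F,F')|\le C_M(|U|+|U'|)^\kappa\operatorname{dist}(U,U')^{-M}\|F\|_\infty\|F'\|_\infty$$
whenever $U,U'$ are finite unions of unit cubes and $F,F'$ depend only on $a|_U$ and $a|_{U'}$ respectively.

Condition (M) holds for i.i.d. fields, for fields with a finite range of dependence, and for $\alpha$-mixing fields with a superpolynomial rate. The ratio $\Lambda/\lambda$ is arbitrary.

For each deterministic $h\in L^2(X)^d$ there is a unique $v\in L^2(\Omega\times X)^d$ such that $\mathbb Ev=h$, $v-h$ is a gradient, and $\nabla^*(av)$ is deterministic (see §2). Put $Bh=\mathbb E[av]$. Then $B$ is a Fourier multiplier and
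$$\mathbb E[\nabla L^{-1}\nabla^*]=\nabla(\nabla^*B\nabla)^{-1}\nabla^*. \tag{1.1}$$
This operator goes back to Conlon and Naddaf [CN] and to an unpublished note of Sigal.

### 1.2 Previous results

Spencer conjectured that the optimal decay of the kernel of $B$ is $|x|^{-3d}$; see [KiL]. The *Bourgain–Spencer conjecture*, as formulated by Duerinckx, Gloria and Lemm [DGL, Conjecture 1.3], states that under suitable mixing and at any contrast, $\hat B$ is $C^{2d-\eta}$ at the origin for all $\eta>0$. It implies that ensemble averages obey higher-order homogenized equations with accuracy $\varepsilon^{2d-\eta}$. For individual solutions the limit is $\varepsilon^{d/2}$.

*Small contrast $\delta$.* For i.i.d. lattice coefficients, Bourgain [B] proved the decay $|x|^{-2d+\eta}$, and Kim and Lemm [KiL] improved it to $|x|^{-3d+C\delta}$. Duerinckx, Lemm and Pagano [DLP] extended the latter bound to the continuum under stretched exponential mixing. Keller and Lemm [KeL] expanded the annealed Green's function to $d+2$ terms (four if $d=3$) and treated up to $d+1$ derivatives; see also [DLP].

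*Arbitrary contrast.* Duerinckx [D] obtained accuracy $\varepsilon^{d-\eta}$, half the conjectured order, for functions of Gaussian fields. Conlon and Dabkowski [CD] proved the kernel bound $|x|^{-d-\beta}$, for some $\beta>0$, in the i.i.d. lattice case. Optimal bounds on two derivatives of the annealed Green's function are in [DD, MO].

Both the conjecture and the optimality of its exponent are listed as open in [DLP].

### 1.3 Results

Fix a smooth radial function $0\le\chi\le1$ with $\chi(\xi)=1$ for $|\xi|\le1$ and $\chi(\xi)=0$ for $|\xi|\ge2$. On $\mathbb Z^d$, let $B(x)$ be the kernel of $B$. On $\mathbb R^d$, let $B(x)$ be the kernel with symbol $\chi\hat B$. By Theorem 1(a), the remaining part of $B$ has off-diagonal decay faster than any power in operator norm.

A function is *log-homogeneous of degree $\nu$* if it is a polynomial in $\log|x|$ whose coefficients are smooth on $\mathbb R^d\setminus\{0\}$ and positively homogeneous of degree $\nu$. For $F_k$ log-homogeneous of degree $\nu-k$, we write $F\sim\sum_{k\ge0}F_k$ if, for all $n$ and $\alpha$,
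$$\nabla^\alpha\Big(F-\sum_{k\le n}F_k\Big)=O\big(|x|^{\nu-n-|\alpha|-1/2}\big)\qquad(|x|\to\infty).$$

Let $\bar a=\hat B(0)$ be the homogenized matrix, and let $\bar G$ be the fundamental solution of $-\nabla\cdot\bar a\nabla$ on $\mathbb R^d$. Put
$$\mathcal T=(a-\bar a)-(a-\bar a)\nabla L^{-1}\nabla^*(a-\bar a).$$
For real $f\neq0$ with $\hat f\in C_c^\infty(\mathbb R^d)$, let $f_r=f(\cdot/r)$ and $Z^r_{ij}=\langle f_re_i,\mathcal Tf_re_j\rangle$. Define
$$\mathcal Q_{ij,kl}=\lim_{r\to\infty}\|f_r\|_4^{-4}\operatorname{Cov}(Z^r_{ij},Z^r_{kl}). \tag{1.2}$$
This is the large-scale covariance of a homogenization commutator, in the sense of Duerinckx, Gloria and Otto [DGO]. Let $\Xi,\Xi'$ be independent centered Gaussian matrices with covariance $\mathcal Q$, and set
$$H(x)=\mathbb E\big[\,\Xi\;\nabla^2\bar G(x)\;\Xi'\;\nabla^2\bar G(x)\;\Xi\;\nabla^2\bar G(x)\;\Xi'\,\big]. \tag{1.3}$$
The matrix $H$ is homogeneous of degree $-3d$.

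**Theorem 1.** *Assume (E) and (M).*

*(a) The symbol $\hat B$ is continuous, and smooth away from $0$. Each of its derivatives is bounded on $\{|\xi|\ge1\}$.*

*(b) The limit (1.2) exists and does not depend on $f$.*

*(c) There are log-homogeneous functions $H_k$ of degree $-3d-k$ such that*
$$B(x)\sim H(x)+\sum_{k\ge1}H_k(x).$$
*In particular, $|\nabla^\alpha B(x)|\le C_\alpha(1+|x|)^{-3d-|\alpha|}$ for every $\alpha$.*

**Corollary 2 (Bourgain–Spencer conjecture).** *Under (E) and (M), $\hat B$ differs from its Taylor polynomial of degree $2d-1$ by $O(|\xi|^{2d}\log(2+1/|\xi|))$.*

*Let $X=\mathbb R^d$, $h\in H^{2d}(\mathbb R^d)^d$, and $-\nabla\cdot a(\cdot/\varepsilon)\nabla u_\varepsilon=\nabla\cdot h$. There are deterministic $\bar u_0,\dots,\bar u_{2d-1}$, determined by $h$ and this polynomial, such that for $\varepsilon\le1/2$,*
$$\Big\|\mathbb E\nabla u_\varepsilon-\sum_{n<2d}\varepsilon^n\nabla\bar u_n\Big\|_{L^2}\le C\varepsilon^{2d}|\log\varepsilon|\,\|h\|_{H^{2d}}.$$

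**Corollary 3.** *Assume (E) and (M), with $X=\mathbb Z^d$ and $d\ge3$. The annealed Green's function $\mathcal G(x)=\mathbb E\,L^{-1}(x,0)$ satisfies*
$$\mathcal G\sim\bar G+\sum_{k\ge1}U_k,$$
*where $U_k$ is log-homogeneous of degree $2-d-k$, and homogeneous if $k<2d$. In particular, $|\nabla^\alpha\mathcal G(x)|\le C_\alpha(1+|x|)^{2-d-|\alpha|}$ for every $\alpha$.*

For optimality we consider two models on $\mathbb Z^d$. Bourgain's *site model* is $a(x)=t_xI$. The *conductance model* is $a(x)=\operatorname{diag}(t_{x,1},\dots,t_{x,d})$. In both, the $t$'s are i.i.d. and non-constant, with any law on $[\lambda,\Lambda]$.

**Theorem 4.** *In both models $H\not\equiv0$, so the exponent $-3d$ is optimal. In the conductance model also $\sum_{i,j}\partial_i\partial_jH_{ij}\not\equiv0$, and the symbol $q^*\hat Bq$ is not of the form polynomial $+\,o(|\xi|^{2d+2})$ at the origin. Thus the order $2d$ in the conjecture cannot be improved.*

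To my knowledge, the endpoint exponent, formula (1.3), the lower bound and the expansions to all orders are new even at small contrast. Degenerate coefficients and power-law correlations are not treated here.

### 1.4 Method

We split $\Pi$ at frequency $1/\ell$ and sum the high-frequency part of the Neumann series exactly. This produces a new random perturbation $V$, local at scale $\ell$. On low frequencies it has size $\ell^{-d/2+\eta}$, whatever the contrast (§3). When $\ell$ is a power of $1/|\xi|$, only finitely many terms of the series in $V$ matter. They can be estimated with absolute values, and the growth of constants with the order is irrelevant (§§4–5). A single term of order four gives (1.3).

The role of irreducible paths and their three long steps is due to [B, KiL]. The fourth-order term of the original series was the evidence for Spencer's conjecture. Changes of reference medium are classical in the theory of composites [Mi]. The principle that coarse-graining reduces contrast is central in [AKM, AK], and estimates akin to Proposition 3.1 appear in [AKM, GO]. We use no results from these works.

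**Conventions.** The scale $\ell$ is always sufficiently large, and constants never depend on it. Estimates containing $\eta$ or $M$ hold for every small $\eta>0$ and every large $M$, with constants depending on them. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

## 2. Renormalization

Multiplying $a$ by $\lambda/\Lambda^2$, we may assume that $a=1-b$ with $|b|\le\rho<1$. This multiplies $B$ and $H$ by the same factor. On $\mathcal H=L^2(\Omega\times X;\mathbb C^d)$ let $P=\mathbb E$ and $P^\perp=1-P$. Deterministic operators commute with $P$.

For a deterministic Fourier multiplier $K$ with $\|K\|\le1$, put
$$\Sigma[K]=Pb(1-KP^\perp b)^{-1}P.$$
By stationarity this is a Fourier multiplier on $L^2(X)^d$. We let it act on $\mathcal H$ in the space variable.

**Lemma 2.1.** *We have $\|\Sigma[K]\|\le\rho$, and*
$$\mathbb E(1-Kb)^{-1}=(1-K\Sigma[K])^{-1},\qquad\mathbb E\big[(b-\Sigma[K])(1-Kb)^{-1}\big]=0.$$

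*Proof.* If $P^\perp v=KP^\perp bv$, then $Pbv=\Sigma[K]Pv$ by definition, and
$$\|Pbv\|^2\le\rho^2\|Pv\|^2+\rho^2\|P^\perp v\|^2-\|P^\perp bv\|^2\le\rho^2\|Pv\|^2.$$
Since $Pv$ can be prescribed, this gives the norm bound. For deterministic $h$, the field $v=(1-Kb)^{-1}h$ satisfies $P^\perp v=KP^\perp bv$ and $Pv=h+KPbv$. Both identities follow. ∎

The field defining $Bh$ is characterized by $v=h+\Pi P^\perp bv$. Hence $B=1-\Sigma$, where $\Sigma=\Sigma[\Pi]$. Since $\nabla L^{-1}\nabla^*=(1-\Pi b)^{-1}\Pi$, the lemma gives (1.1).

Let $\sigma$ be a deterministic multiplier with $\|\sigma\|\le\rho$, called the *reference*. For any contraction $K$ on $\mathcal H$, define the uniformly bounded operators
$$\Gamma[K]=(1-K\sigma)^{-1}K,\qquad V[K]=(b-\sigma)(1-Kb)^{-1}(1-K\sigma).$$
Equivalently, $V[K]=(b-\sigma)(1-\Gamma[K](b-\sigma))^{-1}$. The resolvent identity gives
$$b(1-Kb)^{-1}=\sigma(1-K\sigma)^{-1}+(1-\sigma K)^{-1}V[K](1-K\sigma)^{-1}, \tag{2.1}$$
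$$V[K]-V[K']=V[K]\big(\Gamma[K]-\Gamma[K']\big)V[K']=V[K']\big(\Gamma[K]-\Gamma[K']\big)V[K]. \tag{2.2}$$

Let $\Pi_\ell$ have symbol $(1-\chi(\ell\xi))\hat\Pi(\xi)$. Put $\Sigma_\ell=\Sigma[\Pi_\ell]$ and $T_\ell=b(1-\Pi_\ell b)^{-1}$. Unless stated otherwise, the reference is $\sigma=\Sigma_\ell$. Set
$$V=V_\ell=V[\Pi_\ell],\qquad D=\Gamma[\Pi]-\Gamma[\Pi_\ell].$$
Lemma 2.1 gives $\mathbb EV=0$. By (2.1),
$$V=(1-\Sigma_\ell\Pi_\ell)(T_\ell-\mathbb ET_\ell)(1-\Pi_\ell\Sigma_\ell). \tag{2.3}$$

Write $U^r$ for the $r$-neighborhood of $U\subset X$. A random operator $A$ is *$r$-local* if, for every $U$, the operator $1_UA$ equals $1_UA1_{U^r}$ and depends only on $a|_{U^r}$. It is *quasilocal at scale $\ell$* if $\|A\|\le C$ and, for every $r\ge\ell$, it is almost surely within $C_M(\ell/r)^M$ in norm of an $r$-local operator. Sums and products of quasilocal operators are quasilocal.

**Lemma 2.2.** *The symbols of $\Pi_\ell$ and $\Sigma_\ell$ satisfy $|\partial^\alpha m|\le C_\alpha\ell^{|\alpha|}$. Every multiplier with these bounds is quasilocal at scale $\ell$, and so is $V$.*

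*Proof.* The bounds for $\Pi_\ell$ are clear. Conjugation by $e^{i\zeta\cdot x}$ translates symbols and fixes $b$ and $P$. Differentiating the conjugated formula for $\Sigma_\ell$ in $\zeta$ gives the bounds for $\Sigma_\ell$.

Multiplying a kernel by $\chi(2x/r)$ convolves its symbol with a Schwartz function of width $1/r$, integral one, and vanishing higher moments. By Taylor's formula the symbol changes by at most $C_M(\ell/r)^M$.

It remains to treat $(1-\Pi_\ell b)^{-1}$, and we may assume that $r/\ell$ is large. Replace $\Pi_\ell$ by its $\sqrt{r\ell}$-local approximation. The Neumann series still has ratio at most $(1+\rho)/2$. Truncating it after $\lfloor\sqrt{r/\ell}\rfloor$ terms gives the required $r$-local operator. ∎

A *bump* is a deterministic vector field with $|f(x)|\le C\ell^{-d/2}\langle(x-x_0)/\ell\rangle^{-d-1}$ for some $x_0$. Let $\psi_\zeta$ be the multiplier with symbol $\chi(\ell(\xi-\zeta)/2)$. Since $\hat D$ is supported in $|\xi|\le2/\ell$, we have $D=\psi_0D\psi_0$.

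The operator $W=\psi_\zeta V\psi_{\zeta'}$ has a stationary centered kernel $W(x,y)$. By (2.3) and Lemma 2.2, the following hold uniformly in $\zeta,\zeta'$.

- **(W1)** Each entry of $\ell^dW(x,y)$ equals $\langle f,(T_\ell-\mathbb ET_\ell)g\rangle$ for some bumps $f,g$.
- **(W2)** Almost surely, $|W(x,y)|\le C\ell^{-d}\langle(x-y)/\ell\rangle^{-M}$. For $R\ge\ell$, the matrix $\ell^dW(x,y)$ is within $C(\ell/R)^M$ of one that depends only on $a$ in the ball of radius $R$ about $x$.

## 3. The renormalized perturbation is small

**Proposition 3.1.** *For bumps $f,g$ and every $p<\infty$,*
$$\|\langle f,(T_\ell-\mathbb ET_\ell)g\rangle\|_{L^p(\Omega)}\le C\ell^{-d/2+\eta}.$$

We may take $p$ to be an even integer. We first estimate short products of local operators.

**Lemma 3.2.** *Fix $\theta\in(0,1)$. Let $r=\lceil\ell^\theta\rceil$ and $1\le k\le\log\ell$. Let $A_1,\dots,A_k$ be uniformly bounded $r$-local operators. Let $K_0,\dots,K_k$ be multipliers with*
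$$|\partial^\alpha\hat K_j(\xi)|\le C_\alpha\big(r+\min(\ell,|\xi|^{-1})\big)^{|\alpha|}. \tag{3.1}$$
*For bumps $f,g$, the variable $Y=\langle f,K_0A_1K_1\cdots A_kK_kg\rangle$ satisfies*
$$\|Y-\mathbb EY\|_p\le(C\log\ell)^{k+1}(r/\ell)^{d/2},$$
*with $C$ independent of $k$.*

*Proof.* Tile $X$ by cubes $Q_z$ of side $r$, indexed by $z\in\mathbb Z^d$. The part $(1-\chi(r\xi))\hat K_j$ is quasilocal at scale $r$. The rest is a sum of $O(\log\ell)$ dyadic pieces, with kernels bounded by $CR^{-d}\langle x/R\rangle^{-d-1}$ for scales $r\le R\le\ell$. Hence
$$\sum_z\|1_{Q_z}K_j1_{Q_0}\|\le C\log\ell.$$

Insert $1=\sum_z1_{Q_z}$ before and after each factor in $Y$. This gives $Y=\sum_s\sum_zY_{z,s}$, where $z$ labels the first cube and $s$ lists the positions of the others relative to it. We have $|Y_{z,s}|\le w(s)c_z$, where
$$\sum_sw(s)\le(C\log\ell)^{k+1},\qquad c_z=\|f\|_{L^2(Q_z)}\,r^{d/2}\|g\|_\infty.$$
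The bump bounds give $\sum c_z\le C$ and $\sum c_z^2\le C(r/\ell)^d$.

Fix $s$. The variable $Y_{z,s}$ depends only on $a$ in $U_s+rz$, where $U_s$ is a union of at most $Ck$ tiles. Each such set is within distance $r$ of at most $Ck^2$ others. We can therefore color the indices $z$ with $Ck^2$ colors so that sets of one color are $r$-separated.

Within one color, expand the $p$-th moment of the real or imaginary part of $\sum_z(Y_{z,s}-\mathbb EY_{z,s})$. By (M), it differs from its value for independent summands by at most
$$C(kr^d)^\kappa r^{-M}w(s)^p\Big(\sum c_z\Big)^p=w(s)^pO(\ell^{-\infty}).$$
For independent summands, Hoeffding's inequality gives the bound $Cw(s)^p(\sum c_z^2)^{p/2}$. Take $p$-th roots and sum over the colors and over $s$. ∎

*Proof of Proposition 3.1.* **Step 1: a weak rate.** Expand $T_\ell=\sum_{k\ge1}b(\Pi_\ell b)^{k-1}$ and let $k_0=\lfloor\log\ell/(10\log\log\ell)\rfloor$. By Lemma 3.2 with $\theta=1/2$, the terms $k\le k_0$ contribute a fluctuation of $L^p$ norm at most $\ell^{1/10-d/4+o(1)}$. The other terms have total norm at most $C\rho^{k_0}$. Since $p$ is arbitrary, Markov's inequality gives
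$$\mathbb P\Big(|\langle f,(T_\ell-\mathbb ET_\ell)g\rangle|>e^{-(\log\ell)^{3/4}}\Big)\le C_M\ell^{-M}. \tag{3.2}$$

**Step 2: expansion from a smaller scale.** Fix a small $\theta>0$. Put $\ell_0=\ell^{\theta/2}$ and $N=\lceil\sqrt{\log\ell}\,\rceil$, so that $(C\log\ell)^N=\ell^{o(1)}$. In this step the reference is $\sigma=\Sigma_{\ell_0}$. Write $V_0=V_{\ell_0}$ and $D_0=\Gamma[\Pi_\ell]-\Gamma[\Pi_{\ell_0}]$. By (2.1) and (2.2), $T_\ell$ equals a deterministic operator plus
$$(1-\sigma\Pi_\ell)^{-1}\Big(\sum_{n<N}V_0(D_0V_0)^n+V[\Pi_\ell](D_0V_0)^N\Big)(1-\Pi_\ell\sigma)^{-1}. \tag{3.3}$$

The two outer multipliers and $D_0$ satisfy (3.1) with $r=\lceil\ell^\theta\rceil$. Replacing $V_0$ by its $r$-local approximation changes the sum over $n<N$ by $O(\ell^{-\infty})$. By Lemma 3.2, this sum contributes a fluctuation of at most $\ell^{-(1-\theta)d/2+o(1)}$. It suffices to show that the remainder is $O(\ell^{-\infty})$ in $L^p$.

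Let $\psi$ be the multiplier $\psi_0$ at scale $\ell_0$. Put $W_0=\psi V_0\psi$ and $h=(1-\Pi_\ell\sigma)^{-1}g$. Then
$$(D_0V_0)^Nh=(D_0W_0)^{N-1}D_0\,\psi V_0h.$$
By dyadic decomposition, the kernel of $D_0$ has $L^1$ norm at most $C\log\ell$. By quasilocality,
$$|\psi V_0h(x)|\le C\ell_0^{-d/2}\big\|\langle(\cdot-x)/\ell_0\rangle^{-d}h\big\|_2.$$
The right side is deterministic and has $L^2(dx)$ norm at most $C$.

By (W1), (W2) and (3.2),
$$\ell_0^d\|W_0(x,y)\|_{pN}\le C\min\big(\tau,\langle(x-y)/\ell_0\rangle^{-2d-2}\big),\qquad\tau=e^{-(\log\ell_0)^{3/4}}+(C_M\ell_0^{-M})^{1/(pN)}.$$
Hence $\int\|W_0(0,y)\|_{pN}\,dy\le C\tau^{1/2}$. The inequalities of Hölder, Minkowski and Young now give
$$\|(D_0V_0)^Nh\|_{L^p(\Omega;L^2)}\le(C\log\ell)^N\tau^{(N-1)/2}\le\ell^{o(1)}\Big(e^{-c(\log\ell)^{5/4}}+C_M\ell_0^{-M/(4p)}\Big).$$
This is $O(\ell^{-\infty})$, because $M$ is arbitrary. The other factors in the remainder of (3.3) are bounded. ∎

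**Corollary 3.3.** *Let $k\ge2$. For $1\le j\le k$, let $F_j$ be an entry of a kernel $W(x_j,y_j)$, or its complex conjugate. The frequencies $\zeta,\zeta'$ may depend on $j$. If $R$ is the diameter of $\{x_1,y_1,\dots,x_k,y_k\}$, the joint cumulant satisfies*
$$|\operatorname{cum}(F_1,\dots,F_k)|\le C\ell^{-3dk/2+\eta}\langle R/\ell\rangle^{-M}. \tag{3.4}$$
*Moreover, $\int\|W(0,y)\|_p\,dy\le C\ell^{-d/2+\eta}$.*

*Proof.* Proposition 3.1 and (W1) bound the cumulant by $C\ell^{-3dk/2+\eta}$. We claim that it is also at most $C\ell^{-dk}\langle R/\ell\rangle^{-M}$.

If some $|x_j-y_j|\ge R/4$, this follows from (W2). Otherwise the $x_j$ split into two groups at distance at least $R/(2k)$. Use (W2) to localize each $F_j$ to the ball of radius $R/(8k)$ about $x_j$. The cumulant is a polynomial in mixed moments that vanishes when these factorize over the two groups. So (M) proves the claim.

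A geometric mean of the two bounds, with small weight on the second, gives (3.4). The last assertion follows in the same way from Proposition 3.1 and (W2). ∎

## 4. Graph integrals

In this section all functions are on $\mathbb R^d$. Let $\vartheta=x\cdot\nabla$ be the Euler operator; we use the same letter in the variable $\xi$. Let $\mathcal S^{-\nu}$ be the Fréchet space of smooth $g$ with $|\partial^\alpha g|\le C_\alpha\langle x\rangle^{-\nu-|\alpha|}$. Let $\mathcal S_{\rm cl}^{-\nu}$ consist of those $g$ with
$$\prod_{0\le j<n}(\vartheta+\nu+j)\,g\in\mathcal S^{-\nu-n}\qquad\text{for all }n\ge0,$$
with the corresponding seminorms.

We have $\mathcal S_{\rm cl}^{-\nu-1}\subset\mathcal S_{\rm cl}^{-\nu}$. Both $\partial_i$ and $\vartheta+\nu$ map $\mathcal S_{\rm cl}^{-\nu}$ into $\mathcal S_{\rm cl}^{-\nu-1}$. The translation $\tau_ug=g(\cdot+u)$ satisfies $\vartheta\tau_u=\tau_u(\vartheta-u\cdot\nabla)$. It therefore preserves $\mathcal S_{\rm cl}^{-\nu}$, and each seminorm grows at most polynomially in $u$.

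We use the following form of the Landau–Kolmogorov inequality.

**(I)** If $|F|\le\delta\le1$ and $|\partial^\alpha F|\le C_\alpha h^{-|\alpha|}$ for all $\alpha$ on a ball of radius $h$, then $|\partial^\alpha F|\le C_{\alpha,\eta}\delta^{1-\eta}h^{-|\alpha|}$ at its center.

Consider a finite connected multigraph with marked vertices $s,t$. Loops are allowed. Call it *admissible* if it has no bridge and, when $s\ne t$, every cut separating $s$ from $t$ has at least three edges.

Orient the edges arbitrarily. Give each vertex $v$ a position $z_v$, and let $z_e$ be the difference of the positions of the ends of $e$. For functions $g_e$, define
$$A(x)=\int\prod_eg_e(z_e)\prod_{v\ne s,t}dz_v,\qquad z_s=x,\quad z_t=0.$$
If $s=t$, we set $z_s=0$, and $A$ is a number.

**Lemma 4.1.** *Let the graph be admissible.*

*(a) The multilinear map $(g_e)\mapsto A$ is continuous from $\prod_e\mathcal S^{-d}$ to $\mathcal S^{-3d+\eta}$, or to $\mathbb C$ if $s=t$.*

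*(b) If $s\ne t$, then for each $M$ there is a nonzero polynomial $\mathsf p$, all of whose roots are integers, such that $(g_e)\mapsto\mathsf p(\vartheta)A$ is continuous from $\prod_e\mathcal S_{\rm cl}^{-d}$ to $\mathcal S^{-M}$.*

*Proof.* **(a)** First take $g_e=\langle\cdot\rangle^{-d}$. Call a set $E'$ of edges *spanning* if it connects every vertex to $s$ or $t$. Such a set contains a spanning forest rooted at $\{s,t\}$. Integrating from the leaves, we see that the integral of $\prod_{e\in E'}\langle z_e\rangle^{-d}$ over the region where all $|z_e|\le R$ is at most $C\log^C(2+R)$.

Since there is no bridge, deleting any one edge leaves a spanning set. So the region where the longest edge has length in $[R,2R]$ contributes at most $CR^{-d}\log^C(2+R)$. This proves convergence. It also shows that configurations with an edge longer than $\langle x\rangle^3$ contribute $O(\langle x\rangle^{-3d+\eta})$.

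Suppose now that $s\ne t$ and all edges have length at most $\langle x\rangle^3$. By Menger's theorem there are three edge-disjoint paths from $s$ to $t$. Each contains an edge of length at least $c|x|$. Delete one such edge from each path. Every vertex on the paths is still connected to $s$ or $t$, and every other vertex is still connected to a vertex on the paths. So the remaining edges are spanning. This region therefore contributes at most $C\langle x\rangle^{-3d}\log^C(2+|x|)$.

We turn to derivatives, for general $g_e$. For bounded $x$ we differentiate under the integral. Near a large point $x_0$, put $R=|x_0|/(4m)$, where $m$ is the number of edges. Split each $g_e$ into a short part $\chi(\cdot/R)g_e$ and a long part. In each resulting term, let $\mathcal C$ be the set of vertices joined to $s$ by short edges. If $t\in\mathcal C$, the term vanishes near $x_0$. Otherwise substitute $z_v=x+z_v'$ for $v\in\mathcal C$. Then $x$ appears only in long parts, whose derivatives of order $\alpha$ are bounded by $CR^{-|\alpha|}\langle z\rangle^{-d}$. The previous estimate now proves (a).

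**(b)** We use induction on the number of vertices. Loops give constant factors and can be removed. Suppose $g_e\in\mathcal S_{\rm cl}^{-\nu_e}$ with integers $\nu_e\ge d$, and let $k$ be the number of unmarked vertices. Differentiating $A(\lambda x)=\lambda^{dk}\int\prod g_e(\lambda z_e)$ at $\lambda=1$ gives
$$\Big(\vartheta-dk+\sum_e\nu_e\Big)A=\sum_eA\big[g_e\text{ replaced by }(\vartheta+\nu_e)g_e\big].$$
In every term on the right, $\sum\nu_e$ has increased by one, so the identity can be iterated. Given any $J$, finitely many such operators turn $A$ into a sum of graph integrals, each having an edge $e$ with $g_e\in\mathcal S^{-J}$. Consider one of these integrals, $A'$.

If $e$ joins $s$ and $t$, factor out $\langle x\rangle^{d-J}$. By (a), $A'\in\mathcal S^{-M}$ for large $J$. This also covers graphs with two vertices.

Otherwise $e$ has an unmarked end. Using $u=z_e$ as an integration variable, we get
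$$A'(x)=\int g_e(u)A_u(x)\,du.$$
Here $A_u$ is an integral for the graph with $e$ contracted, in which some edge functions are translated by $\pm u$. The contracted graph is admissible, because its cuts are cuts of the original graph. By induction there is a polynomial $\mathsf p_e$ with
$$|\mathsf p_e(\vartheta)A_u(x)|\le C\langle u\rangle^{C'}\langle x\rangle^{-M-1},$$
where $\mathsf p_e$ and $C'$ do not depend on $J$. For large $J$ we conclude that $\mathsf p_e(\vartheta)A'=O(\langle x\rangle^{-M-1})$. This function lies in $\mathcal S^0$ by (a), so it lies in $\mathcal S^{-M}$ by (I).

Polynomials in $\vartheta$ commute and preserve $\mathcal S^{-M}$. We take $\mathsf p$ to be the product of all those used. The estimates are uniform on bounded sets, which gives continuity. ∎

We also need three standard Fourier facts. The first two follow by dyadic decomposition.

- **(F1)** If $A\in\mathcal S^{-d-\nu}$ with $\nu>0$ not an integer, then $|\partial^\alpha\hat A(\xi)|\le C_\alpha(1+|\xi|^{\nu-|\alpha|})$.
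- **(F2)** If $m$ has compact support and $|\partial^\alpha m|\le C_\alpha|\xi|^{\nu-|\alpha|}$ for all $\alpha$, with $\nu>-d$, then $\check m\in\mathcal S^{-d-\nu}$.
- **(F3)** If $m$ is log-homogeneous of degree $\nu>-d$, then on $|x|\ge1$ the function $(\chi m)^\vee$ is a log-homogeneous function of degree $-d-\nu$ plus a Schwartz function. No logarithm appears if $m$ has none.

## 5. The renormalized series

Define the Fourier multipliers
$$S_n=PV(DP^\perp V)^{n-1}P,\qquad n\ge1.$$
Note that $S_1=0$. A bound "in $\mathcal S^{-\nu}$" refers to every seminorm.

**Proposition 5.1.** *Let $n\ge2$ and let $\zeta$ be any frequency. There are matrix functions $\phi_n,A_n$ on $\mathbb R^d$, depending on $\ell$ and $\zeta$, such that*
$$\hat S_n(\xi)=\ell^{-nd/2}\big(\phi_n+\hat A_n\big)(\ell\xi)\qquad\text{for }|\xi-\zeta|\le2/\ell.$$
*They have the following properties, uniformly in $\zeta$.*

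*(i) The function $\phi_n$ and all its derivatives are $O(\ell^\eta)$, and $A_n=O(\ell^\eta)$ in $\mathcal S^{-3d+\eta}$.*

*(ii) For each $M$ there is a nonzero polynomial $\mathsf p$ with only integer roots, independent of $\ell$, such that $\mathsf p(\vartheta)A_n=O(\ell^\eta)$ in $\mathcal S^{-M}$.*

*(iii) $A_2=A_3=0$.*

*The same holds if some factors $V$ are replaced by $V^*$, and some factors $D$ by $D^*$ or $D^*D$.*

*Proof.* **Edge functions.** Let $g$ be the function on $\mathbb R^d$ with $\hat g(\xi)=\hat D(\xi/\ell)$, supported in $|\xi|\le2$. The kernel of $D$ is $\ell^{-d}g(x/\ell)$. In polar coordinates $\xi=t\omega$, the function $\hat g$ is smooth up to $t=0$, uniformly in $\ell$. This follows from the formula for $\hat\Pi$ and from Lemma 2.2.

The Fourier transform of $\prod_{j<k}(\vartheta+d+j)g$ is $(-t)^k\partial_t^k\hat g$. So (F2) shows that $g$ is bounded in $\mathcal S_{\rm cl}^{-d}$. The same argument applies to $D^*$ and $D^*D$.

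**Partitions.** Since $D=\psi_0D\psi_0$, the kernel of $\psi_\zeta S_n\psi_\zeta$ at $(x_1,y_n)$ is
$$\int\mathbb E\big[W_1(x_1,y_1)D(y_1-x_2)P^\perp W_2(x_2,y_2)\cdots D(y_{n-1}-x_n)P^\perp W_n(x_n,y_n)\big]. \tag{5.1}$$
Each $W_j$ is a kernel as in §2, and each $P^\perp$ acts on everything to its right. The integral is over the other $2n-2$ variables. It converges absolutely, by (W2) and because $\langle x\rangle^{-d}\in L^p$ for all $p>1$. We expand the matrix products and work entry by entry.

Say that a partition $\pi$ of $\{1,\dots,n\}$ *splits at* $j<n$ if $\{1,\dots,j\}$ is a union of blocks. Call $\pi$ *irreducible* if it splits nowhere. Then
$$\mathbb E[F_1P^\perp F_2\cdots P^\perp F_n]=\sum_{\pi\text{ irreducible}}\ \prod_{\mathcal C\in\pi}\operatorname{cum}(F_j:j\in\mathcal C).$$
To check this standard identity, write $P^\perp=1-P$ and expand moments in cumulants. A partition then receives the coefficient $\sum_J(-1)^{|J|}$, where $J$ runs over the subsets of its splitting points. In (5.1), partitions with a singleton do not contribute, because $\mathbb EW_j=0$.

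To an irreducible $\pi$ associate the graph whose vertices are its blocks. For each $j<n$, an edge joins the block of $j$ to the block of $j+1$. Let $s$ and $t$ be the blocks of $1$ and $n$. The edges form a walk from $s$ to $t$. A bridge would be a splitting point, so there is none. The walk crosses each cut separating $s$ from $t$ an odd number of times, hence at least three times. So the graph is admissible.

**Rescaling.** In each block choose one of its variables as base point. Choose $x_1$ for $s$ and, if $t\ne s$, choose $y_n$ for $t$. Write every other variable as the base point of its block plus $\ell u_i$. By stationarity, the product of cumulants depends only on $u=(u_i)$. By (3.4), it is at most $C\ell^{-3dn/2+\eta}\langle u\rangle^{-M}$.

For fixed $u$, the integral over the remaining base points becomes, after rescaling by $\ell$, a graph integral $A_u$. Its edge functions are entries of $g$ translated by $O(|u|)$. On the lattice we first get a Riemann sum of mesh $1/\ell$. The integrand has spectrum in a ball of radius $4n$ in each variable, so by Poisson summation the sum equals the integral for large $\ell$. For the same reason, the lattice and continuum Fourier transforms of $A_u(\cdot/\ell)$ agree on $[-\pi,\pi]^d$.

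Suppose $s\ne t$. The cumulants, the $n-1$ factors $D$, and the $2n-2$ integrations give the power
$$\ell^{-3dn/2}\,\ell^{-d(n-1)}\,\ell^{d(2n-2)}=\ell^{-nd/2-d}.$$
So $\pi$ contributes to (5.1) the term
$$\ell^{-nd/2-d}\int A_u\big((x_1-y_n)/\ell\big)\,d\mu(u),\qquad\text{where }\int\langle u\rangle^Md|\mu|\le C\ell^\eta. \tag{5.2}$$
Let $A_n$ be the sum of the functions $\int A_u\,d\mu(u)$ over these partitions. Its bounds in (i) and (ii) follow from Lemma 4.1, since translations cost only powers of $\langle u\rangle$.

Suppose $s=t$. Then $y_n-x_1=\ell u_*$ is one of the offsets. The contribution to the symbol is $\ell^{-nd/2}\int e^{i\ell\xi\cdot u_*}A_u\,d\mu(u)$, with $\mu$ as in (5.2) and $|A_u|\le C\langle u\rangle^C$. These terms form $\phi_n$.

For $n=2,3$, the only partition without singletons has one block. This gives (iii). ∎

## 6. Proof of Theorem 1

### 6.1 Finite expansion and part (a)

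Consider the contractions $K_1=\Pi P^\perp+\Pi_\ell P$ and $K_2=\Pi P^\perp$. With $\Gamma_\ell=\Gamma[\Pi_\ell]$, we have
$$\Gamma[K_1]=\Gamma_\ell+DP^\perp,\qquad\Gamma[K_2]=\Gamma[K_1]-\Gamma_\ell P.$$
Put $S=PV[K_1]P$ and $\Delta=PV[K_2]P$. Since $PK_2=K_2P=0$, we have $\Delta=\Sigma-\Sigma_\ell$. Identity (2.2) gives, for every $N$,
$$\Delta=S-S\Gamma_\ell\Delta,\qquad S=\sum_{n\le N}S_n+PV[K_1](DP^\perp V)^NP. \tag{6.1}$$

Let $R=(DP^\perp V)^NP$. The operator $R^*R$ has the form covered by Proposition 5.1, with $n=2N$. Hence $\|R\|\le C\ell^{-Nd/2+\eta}$. Taking $N=2$, we find
$$\|S\|+\|\Sigma-\Sigma_\ell\|\le C\ell^{-d+\eta}. \tag{6.2}$$

For fixed $N\ge3$, put $S'=\sum_{n\le N}S_n$ and
$$m_\ell=\hat\Sigma_\ell+\sum_{0\le j<N}(-\hat S'\hat\Gamma_\ell)^j\hat S'.$$
By (6.1) and (6.2), $\|\hat\Sigma-m_\ell\|_\infty\le C\ell^{1-N}$. By Lemma 2.2, Proposition 5.1 and (F1), $m_\ell$ is continuous and
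$$|\partial^\alpha m_\ell(\xi)|\le C(\ell+|\xi|^{-1})^{|\alpha|}\qquad\text{for all }\alpha.$$
So (I) gives $|\partial^\alpha(m_{2\ell}-m_\ell)|\le C\ell^{2-N}(\ell+|\xi|^{-1})^{|\alpha|}$. For $|\alpha|\le N-3$ this is summable over dyadic $\ell$. Since $N$ is arbitrary, $\hat\Sigma$ is continuous, smooth away from $0$, and
$$|\partial^\alpha\hat\Sigma(\xi)|\le C_\alpha(1+|\xi|^{-1})^{|\alpha|}. \tag{6.3}$$
This proves (a).

Now apply (I) to $\hat\Sigma-m_\ell$. Since $\hat\Gamma_\ell=0$ on $|\xi|<1/\ell$, we obtain, for all $N\ge3$ and all $\alpha$,
$$\Big|\partial^\alpha\Big(\hat\Sigma-\hat\Sigma_\ell-\sum_{n=2}^N\hat S_n\Big)(\xi)\Big|\le C\ell^{2-N}|\xi|^{-|\alpha|}\qquad(0<|\xi|<1/\ell). \tag{6.4}$$
From now on $\zeta=0$ and $W=\psi_0V\psi_0$. This kernel is real.

### 6.2 Part (b)

Put $\bar a_\ell=1-\hat\Sigma_\ell(0)$ and
$$c_{ij,kl}(u)=\mathbb E[W_{ij}(0,u_1)W_{kl}(u_2,u_3)],\qquad\mathcal Q^\ell=\int_{X^3}c(u)\,du.$$
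By (3.4), $\int|c(u)|\langle u/\ell\rangle\,du\le C\ell^\eta$. We show that the limit (1.2) exists and that
$$|\bar a_\ell-\bar a|+|\mathcal Q^\ell-\mathcal Q|\le C\ell^{-1/2+\eta}. \tag{6.5}$$
The bound on $\bar a_\ell$ follows from (6.2).

Let $\ell^{3/2}/4\le r\le4\ell^{3/2}$, and put $\bar\sigma=1-\bar a$. With reference $\bar\sigma$, the operator $V[\Pi]$ equals $-\mathcal T$. Compare (2.1) for the references $\bar\sigma$ and $\Sigma_\ell$. Up to a deterministic constant, we get
$$-Z^r_{ij}=\langle h_i',V[\Pi]h_j\rangle,\qquad h_j=(1-\Pi\Sigma_\ell)^{-1}(1-\Pi\bar\sigma)f_re_j.$$
Here the reference is again $\Sigma_\ell$, and $h_i'$ is defined like $h_i$ with $\Sigma_\ell^*$ and $\bar\sigma^*$.

On the support of $\hat f_r$ we have $|\hat\Sigma_\ell-\bar\sigma|\le C(\ell/r+\ell^{-d+\eta})\le C\ell^{-1/2}$. By the Hausdorff–Young inequality,
$$\|h_j-f_re_j\|_4+\|h_i'-f_re_i\|_4\le C\ell^{-1/2}r^{d/4}. \tag{6.6}$$

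Both $h_j$ and $h_i'$ are fixed by $\psi_0$. So (2.2) gives
$$\langle h_i',V[\Pi]h_j\rangle=\langle h_i',Wh_j\rangle+\langle W^*h_i',(D+DV[\Pi]D)Wh_j\rangle.$$
By Corollary 3.3, the last term has $L^2(\Omega)$ norm at most $C\ell^{-d+\eta}r^d\le C\ell^{-1/2+\eta}r^{d/2}$. For deterministic $h,h'$, Hölder's inequality and the bound on $c$ give
$$\|\langle h',Wh\rangle\|_{L^2(\Omega)}\le C\ell^\eta\|h'\|_4\|h\|_4.$$
By (6.6), $Z^r_{ij}-\mathbb EZ^r_{ij}$ is therefore within $C\ell^{-1/2+\eta}r^{d/2}$ of $-\langle f_re_i,Wf_re_j\rangle$ in $L^2(\Omega)$. The covariance of the latter variables is
$$\int c(u)\int f_r(x)f_r(x+u_1)f_r(x+u_2)f_r(x+u_3)\,dx\,du=\|f_r\|_4^4\big(\mathcal Q^\ell+O(\ell^{1+\eta}/r)\big).$$

Thus $\|f_r\|_4^{-4}\operatorname{Cov}(Z^r)=\mathcal Q^\ell+O(\ell^{-1/2+\eta})$. One value of $r$ serves for all $\ell'\in[\ell,2\ell]$, so $|\mathcal Q^{\ell'}-\mathcal Q^\ell|\le C\ell^{-1/2+\eta}$. Summing over dyadic scales proves (b) and (6.5).

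### 6.3 The complete expansion

Fix an integer $M\ge1$ and put $N=2M+2$. By Proposition 5.1 and Lemma 2.2, there is a nonzero polynomial $\mathsf p_1$ with only integer roots such that
$$\mathsf p_1(\vartheta)\Big[\Big(\hat\Sigma_\ell+\sum_{n=2}^N\hat S_n\Big)(\cdot/\ell)\Big]$$
is bounded in $C^{3M}$ on the unit ball, uniformly in $\ell$. Here we used that the Fourier transform turns $\vartheta$ into $-d-\vartheta$.

In polar coordinates, $\prod_{j<3M}(\vartheta-j)=t^{3M}\partial_t^{3M}$. So $\mathsf p(\vartheta)=\mathsf p_1(\vartheta)\prod_{j<3M}(\vartheta-j)$ satisfies, by (6.4),
$$|\mathsf p(\vartheta)\hat\Sigma(\xi)|\le C(\ell|\xi|)^{3M}+C\ell^{-2M}\qquad(0<|\xi|<1/\ell).$$
The left side does not depend on $\ell$. Choosing $\ell=|\xi|^{-2/3}$ bounds it by $C|\xi|^M$. By (6.3) and (I), the function $F=\mathsf p(\vartheta)\hat\Sigma$ then satisfies
$$|\partial^\alpha F(\xi)|\le C_\alpha|\xi|^{M-1/2-|\alpha|}\qquad(0<|\xi|\le1). \tag{6.7}$$

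Each factor $\vartheta-j$ has a right inverse preserving the class (6.7). It is
$$F\mapsto t^j\int_{t_0}^tF(t'\omega)\,t'^{-j-1}dt',$$
with $t_0=0$ if $j<M$ and $t_0=1$ otherwise. Smooth solutions of $\mathsf p(\vartheta)F=0$ are finite sums of log-homogeneous functions of integer degree. So $\hat\Sigma$ is such a sum plus a function in the class (6.7).

The terms of degree less than $M$ are uniquely determined. None has negative degree, because $\hat\Sigma$ is bounded. Since $M$ is arbitrary, **$\hat B$ has a complete log-homogeneous expansion at $0$, in degrees $0,1,2,\dots$, which can be differentiated termwise.**

By (F2) and (F3), $(\chi\hat B)^\vee$ has a complete log-homogeneous expansion at infinity, in integer degrees. On the lattice it differs from $B(x)$ by a rapidly decaying function, by (a), and its finite differences are averages of its derivatives. It remains to show that the expansion begins with $H$.

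### 6.4 The leading term

Put $\tilde H=(1-\chi)H\in\mathcal S^{-3d}$. For $n=4$, the only irreducible partition without singletons and with $s\ne t$ is $\{1,3\},\{2,4\}$. Its graph consists of three edges joining $s$ and $t$. In (5.2), $A_u(x)$ is therefore a product of entries of $g$ at the points $x+O(|u|)$, $-x+O(|u|)$ and $x+O(|u|)$.

Removing these translations changes $A_4$ by $O(\ell^\eta)$ in $\mathcal S^{-3d-1}$. Each of the two covariances then integrates to $\mathcal Q^\ell$. With summation over repeated indices,
$$A_4(x)_{ij}=\mathcal Q^\ell_{ik,pq}\,\mathcal Q^\ell_{lm,nj}\;g_{kl}(x)\,g_{mp}(-x)\,g_{qn}(x)+O(\ell^\eta)\quad\text{in }\mathcal S^{-3d-1}.$$

At $t=0$ we have $\hat g=\omega\otimes\omega/(\omega\cdot\bar a_\ell\omega)$. This is the symbol of $-\nabla^2\bar G_\ell$, where $\bar G_\ell$ is the fundamental solution for $\bar a_\ell$. By (F2), $g+(1-\chi)\nabla^2\bar G_\ell$ is bounded in $\mathcal S^{-d-1}$. The Hessian is even, so (6.5) and (1.3) give
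$$A_4=-\tilde H+E_1+E_2,\qquad E_1=O(\ell^\eta)\text{ in }\mathcal S^{-3d-1},\quad E_2=O(\ell^{-1/2+\eta})\text{ in }\mathcal S^{-3d}.$$

By homogeneity, $\ell^{-2d}\widehat{\tilde H}(\ell\xi)$ is the Fourier transform of $(1-\chi(x/\ell))H(x)$. Its derivatives of order $k$ differ from those of $\widehat{\tilde H}(\xi)$ by $O(\ell^k)$.

Let $k=|\alpha|\ge6d+3$. Use (6.4) with $N=3d+4$, together with Proposition 5.1 and (F1). For $0<|\xi|<1/\ell$ we obtain
$$\big|\partial^\alpha(\hat B-\widehat{\tilde H})(\xi)\big|\le C\Big(\ell^k+\ell^{-3d-2}|\xi|^{-k}+|\xi|^{2d-k-\eta}\big(\ell|\xi|+\ell^{-1/2}+\ell^{-d/2}\big)\Big).$$
The term $\ell^k$ covers $\hat\Sigma_\ell$, all the $\phi_n$, and the change of cutoff in $\tilde H$. The last three terms come from $E_1$, from $E_2$, and from the $A_n$ with $n\ge5$.

With $\ell=|\xi|^{-2/3}$, the right side is $O(|\xi|^{2d+1/4-k})$ as $\xi\to0$. Integrate this bound repeatedly in the punctured ball, which is connected since $d\ge2$. After subtracting a polynomial, we obtain the same bound for all $\alpha$. By (F2), $(\chi\hat B)^\vee-\tilde H\in\mathcal S^{-3d-1/4}$. Together with §6.3, this proves (c). ∎

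## 7. Proofs of the corollaries

*Corollary 2.* By Theorem 1, the Taylor remainder of $\hat B$ for $|\xi|\le1$ is at most
$$C\int\min\big((|x||\xi|)^{2d},(|x||\xi|)^{2d-1}\big)\langle x\rangle^{-3d}dx\le C|\xi|^{2d}\log(2+1/|\xi|).$$
For $|\xi|\ge1$ the bound is trivial.

By (1.1), $\mathbb E\nabla u_\varepsilon$ is obtained from $h$ by the multiplier
$$-\frac{\omega\otimes\omega}{\omega\cdot\hat B(t\omega)\omega},\qquad\omega=\xi/|\xi|,\quad t=\varepsilon|\xi|.$$
The denominator has real part at least $1-\rho$. So this multiplier is a polynomial in $t$ of degree less than $2d$, with coefficients bounded in $\omega$, plus $O(t^{2d}\log(2+1/t))$. The polynomial defines the $\bar u_n$, and Plancherel's theorem gives the estimate. ∎

*Corollary 3.* By (1.1), $\hat{\mathcal G}=1/(q^*\hat Bq)$. This is smooth away from $0$. By §6.3, it has a complete log-homogeneous expansion at $0$ in degrees $k-2$, $k\ge0$, starting with $1/(\xi\cdot\bar a\xi)$. By Corollary 2, no logarithm occurs for $k<2d$. Apply (F2) and (F3). ∎

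## 8. Proof of Theorem 4

In both models $a$ is symmetric. Hence so are $\bar a$, $Z^r$ and $\Xi$.

### Step 1: the variance of $\operatorname{tr}(\bar a^{-1}\Xi)$ is positive

Put $Y=\operatorname{tr}(\bar a^{-1}Z^r)$, $w_j=\bar a^{-1/2}e_j$, and
$$v_j=f_rw_j-\nabla L^{-1}\nabla^*(a-\bar a)f_rw_j=(1-\Pi b)^{-1}(1-\Pi\bar\sigma)f_rw_j.$$
For a site or edge $\iota$, let $v(\iota)$ denote the components of $v$ on which $t_\iota$ acts. Differentiating $\mathcal T$ gives $\partial Y/\partial t_\iota=\sum_j|v_j(\iota)|^2$.

By the resolvent identity, changing $t_\iota$ within $[\lambda,\Lambda]$ changes $v_1$ by at most $C|v_1(\iota)|$ in $L^2$. So the values of $|v_1(\iota)|$ for different $t_\iota$ are comparable. Resampling $t_\iota$ independently, we find
$$\operatorname{Cov}(Y,t_\iota)\ge\operatorname{Var}(t_\iota)\,\mathbb E\inf_{t_\iota}\frac{\partial Y}{\partial t_\iota}\ge c|\mathbb Ev_1(\iota)|^2.$$
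Bessel's inequality gives $\operatorname{Var}Y\ge c\|\mathbb Ev_1\|_4^4$.

By Lemma 2.1, $\mathbb Ev_1=(1-\Pi\Sigma)^{-1}(1-\Pi\bar\sigma)f_rw_1$. By continuity of $\hat\Sigma$ and the Hausdorff–Young inequality, this is $f_rw_1+o(r^{d/4})$ in $L^4$. Thus $\operatorname{Var}Y\ge cr^d$, which proves the claim.

### Step 2: $H\not\equiv0$

Change coordinates linearly so that $\bar a=I$. This replaces $\Xi$ by $\bar a^{-1/2}\Xi\bar a^{-1/2}$. Up to a positive constant, $H$ becomes $-|x|^{-3d}F(x)$, where
$$F=\mathbb E[\Xi\Theta\Xi'\Theta\Xi\Theta\Xi'],\qquad\Theta=I-d\,\frac{x\otimes x}{|x|^2}.$$
Let $\mathsf q(x)=\mathbb E(x\cdot\Xi x)^2$. The matrix $|x|^6F$ is polynomial, and
$$|x|^6F\equiv-\tfrac{d^3}{16}\,\nabla\mathsf q\otimes\nabla\mathsf q\pmod{|x|^2}. \tag{8.1}$$

Suppose that $F\equiv0$. Then $\nabla\mathsf q$ vanishes on the complex cone $\sum x_i^2=0$, so $|x|^2$ divides $\nabla\mathsf q$. By Euler's identity, $\mathsf q=|x|^2\mathsf q_1$ for a quadratic form $\mathsf q_1$. Differentiating shows that $\mathsf q_1$ also vanishes on the cone. Hence $\mathsf q=c|x|^4$, and $c>0$ by Step 1. Polarization gives
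$$\mathcal Q_{ij,kl}+\mathcal Q_{ik,lj}+\mathcal Q_{il,jk}=c(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}). \tag{8.2}$$

Rotate about $e_1$ so that $(\mathcal Q_{1j,1k})_{j,k\ge2}$ is diagonal, with entries $\gamma_j\ge0$. By (8.2), for $j,k\ge2$,
$$\mathcal Q_{11,11}=c,\qquad\mathcal Q_{11,1j}=0,\qquad\mathcal Q_{11,jk}=(c-2\gamma_j)\delta_{jk}.$$
The Cauchy–Schwarz inequality gives $|c-2\gamma_j|\le c$, so $\gamma_j\le c$.

With $\theta_1=1-d$ and $\theta_j=1$ for $j\ge2$, we have
$$F_{11}(e_1)=\sum_{j,k,l}\theta_j\theta_k\theta_l\,\mathcal Q_{1j,kl}\mathcal Q_{1l,jk}.$$
For $j,k,l\ge2$, the cyclic sum of $\mathcal Q_{1j,kl}$ vanishes by (8.2). These terms therefore add up to $-\frac12\sum\mathcal Q_{1j,kl}^2\le0$. The other terms add up to
$$-(d-1)^3c^2-(d-1)\sum_{j\ge2}(2c\gamma_j-3\gamma_j^2).$$
Consequently,
$$0=-F_{11}(e_1)\ge(d-1)^2(d-2)c^2+(d-1)\sum_{j\ge2}(c-\gamma_j)(c+3\gamma_j).$$
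This is impossible for $d\ge3$. For $d=2$ it forces $\gamma_2=c$. Then $\operatorname{Var}(\operatorname{tr}\Xi)=4(c-\gamma_2)=0$, contradicting Step 1.

### Step 3: the conductance model

The law of the conductances is invariant under signed permutations of the coordinates. So $\bar a$ is scalar and $\mathcal Q$ is invariant. (On edges, a reflection also shifts some test functions by one lattice step. This is within the error (6.6) and does not affect the limit.) Therefore
$$\mathcal Q_{ij,kl}=\beta\,\delta_{ij}\delta_{kl}+\gamma(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+\mu\,1_{i=j=k=l},\qquad\gamma\ge0.$$

Suppose that $\sum\partial_i\partial_jH_{ij}\equiv0$. By (8.1), the polynomial $|x|^{3d+10}\sum\partial_i\partial_jH_{ij}$ is a nonzero multiple of $\mathsf q^2$ modulo $|x|^2$. At $x=(1,\sqrt{-1},0,\dots,0)$ we have $\mathsf q=2\mu$. So $\mu=0$.

Put $\nu=\beta+\gamma$. By Step 1, $0<\operatorname{Var}(\operatorname{tr}\Xi)=d^2\beta+2d\gamma\le d^2\nu$. For symmetric matrices $A$,
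$$\mathbb E[\Xi A\Xi]=\nu A+\gamma(\operatorname{tr}A)I,\qquad\mathbb E[\operatorname{tr}(A\Xi)\,\Xi]=2\gamma A+\beta(\operatorname{tr}A)I.$$
Since $\operatorname{tr}\Theta^2=d(d-1)$, these identities give
$$F=(\nu^2+2\gamma^2)\Theta^3+d(d-1)\gamma(2\nu-\gamma)\Theta.$$

The matrices $\Theta$ and $\Theta^3$ have the form $I-m\,x\otimes x/|x|^2$, with $m=d$ and $m=1+(d-1)^3$ respectively. Direct differentiation gives
$$\sum_{i,j}\partial_i\partial_j\Big[|x|^{-3d}\Big(\delta_{ij}-m\frac{x_ix_j}{|x|^2}\Big)\Big]=(2d+2)\big(3d-(2d+1)m\big)|x|^{-3d-2}.$$
It follows that $\sum\partial_i\partial_jH_{ij}$ is a positive multiple of
$$\big[(2d-3)\nu^2+4(d-1)\nu\gamma+2(d-2)\gamma^2\big]\,|x|^{-3d-2}.$$
This is strictly positive, a contradiction.

By Theorem 1, the kernel of $\nabla^*B\nabla$ is $-\sum\partial_i\partial_jH_{ij}+o(|x|^{-3d-2})$. If $q^*\hat Bq$ were a polynomial plus $o(|\xi|^{2d+2})$, all terms of degree at most $2d+2$ in its log-homogeneous expansion would be polynomials. By (F2), the kernel would then be $o(|x|^{-3d-2})$, which we have just excluded. ∎
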